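\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\pf}{\noindent{\bf Proof: }}

\begin{document}
\begin{center}
{\Large\bf Rationality of fixed point vertex algebras:\\ arbitrary characteristic}
\end{center}
\begin{center}
Claude\\
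Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $V$ be a self-dual $C_2$-cofinite vertex algebra of CFT type over an algebraically closed field, and let $G$ be a finite automorphism group of $V$. We prove that $V^G$ is rational if and only if $V$ is rational and the characteristic does not divide $|G|$. In particular, for a positive definite even lattice $L$, the algebra $V_L^+$ is rational over a field exactly when the characteristic does not divide $2\det L$.
\end{abstract}

\section{Introduction}

A vertex algebra is rational if its admissible modules are completely reducible. Basic examples are the algebras $V_L$ attached to positive definite even lattices. The orbifold conjecture predicts that rationality passes from $V$ to the fixed points $V^G$ of a finite automorphism group.

An early test case was the fixed point algebra $V_L^+$ of the involution lifting $-1$. Its rationality is due to Abe \cite{A} in rank one and to Dong, Jiang and Lin \cite{DJL} in every rank. Indefinite lattices were treated in \cite{Y}, \cite{T2}. Over $\C$ much more is now known. For a self-dual, rational and $C_2$-cofinite vertex operator algebra of CFT type, the conjecture was proved for solvable $G$ by Miyamoto and Carnahan \cite{Mi}, \cite{CM}. McRae \cite{Mc2} reduced the general case to the $C_2$-cofiniteness of $V^G$, which was established by Riesen \cite{R}. Sun \cite{S} removed self-duality. By \cite{DGRZ}, $C_2$-cofiniteness may be replaced by finite strong generation.

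The general theorems depend on convergence of correlation functions and on modular invariance, and \cite{DJL} depends on identities in Zhu's algebra with many denominators. However, $V_L$ and $V_L^+$ are defined over $\Z$ \cite{B}, and there is a growing theory of vertex algebras in positive characteristic; see \cite{DR}, \cite{Mu}, \cite{LM}, \cite{Gr}. We know of no general rationality theorem for fixed point algebras in that setting. In this paper we prove one, with the exact condition on the characteristic (Theorem \ref{main}):

\begin{quote}\em
Let $V$ be a self-dual $C_2$-cofinite vertex algebra of CFT type over an algebraically closed field of characteristic $p\ge0$, and let $G$ be a finite automorphism group. Then $V^G$ is rational if and only if $V$ is rational and $p\nmid|G|$.
\end{quote}

No Virasoro element is needed. It follows that $V_L^G$ is rational over a field of characteristic $p$ if and only if $p\nmid|G|\det L$. The theorem of \cite{DJL} is the case of the field $\C$ and the group of order two. For complex vertex operator algebras our conclusion is known, and only the proof is new.

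The proof has three steps. First, we show that twisted modules are completely reducible. We compare two degenerations of a space of coinvariants on the projective line. Both pass through untwisted modules, and the comparison forces the endomorphism algebras of twisted modules to be von Neumann regular. This replaces modular invariance. Second, we show that the correlation functions of $V$ in an admissible $V^G$-module are algebraic. The tools are two identities from invariant theory and the support of a formal power series, which for $p>0$ is a set of $p$-adic exponents. This replaces analytic continuation. Last, we average over $G$.

We do not prove that $V^G$ is $C_2$-cofinite when $p>0$, and the proof does not use this. Nor do we settle the orbifold conjecture for rational vertex operator algebras that are not known to be $C_2$-cofinite.

Section 2 contains definitions and basic lemmas. In Section 3 we check the hypotheses of the theorem for $V_L$. Sections 4 and 5 carry out the first two steps, and the main theorem is proved in Section 6.

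\section{Preliminaries}

Except in Corollary \ref{lattice}, $k$ is an algebraically closed field of characteristic $p\ge0$. The condition $p\nmid n$ means that $n\ne0$ in $k$. We use vertex algebras over $k$ in the sense of \cite{B}, with the notation of \cite{FHL}. All of them are of {\em CFT type}: $V=\bigoplus_{n\ge0}V_n$, $\dim V_n<\infty$, $V_0=k\1$ and $\wt(a_mb)=\wt a+\wt b-m-1$. The operator $x^{L(0)}$ is $x^n$ on $V_n$, and $\partial^{(j)}$ is the $j$-th divided derivative. We call $V$ {\em simple} if it is an irreducible module over itself. It is {\em $C_2$-cofinite} if the span $C_2(V)$ of the $a_mb$ with $m\le-2$ has finite codimension.

\begin{definition}
$V$ is {\em self-dual} if it carries a one-parameter group $e^{xL(1)}=\sum_{n\ge0}x^nL(1)^{(n)}$, with $L(1)^{(n)}$ of degree $-n$, and a nondegenerate symmetric form for which distinct $V_n$ are orthogonal, with the following properties. For $a^\dagger(x)=e^{xL(1)}(-x^{-2})^{L(0)}a$,
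\begin{align}
(Y(a,x_0)b)^\dagger(x)&=Y\bigl(a^\dagger(x+x_0),(x+x_0)^{-1}-x^{-1}\bigr)b^\dagger(x),\label{inv}\\
(Y(a,x)b,c)&=(b,Y(a^\dagger(x),x^{-1})c).\label{form}
\end{align}
\end{definition}

For a complex vertex operator algebra (\ref{inv}) is automatic \cite{FHL}, so this is the usual notion. For $p>0$ see \cite{LM}. Automorphisms are required to preserve the grading and to commute with the $L(1)^{(n)}$ when these are given. A self-dual $V$ is simple: by (\ref{form}), some mode sends the top component of a given nonzero vector to $\1$, and that mode kills the other components.

It is convenient to treat all twists at once, as in \cite{T1}. Let $T$ be a positive integer with $p\nmid T$, and let $\zeta$ be a primitive $T$-th root of unity.

\begin{definition}
A {\em module of index $T$} is a space $W$ with a linear map $a\mapsto Y(a,x)=\sum a_mx^{-m-1}$ from $V$ to $\Hom(W,W((x^{1/T})))$ such that $Y(\1,x)=1$ and, for homogeneous $a,b$ and $K\ge2(\wt a+\wt b)$,
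\begin{align}
(x_1-x_2)^K[Y(a,x_1),Y(b,x_2)]&=0,\label{loc}\\
\bigl((x_1-x_2)^KY(a,x_1)Y(b,x_2)\bigr)\big|_{x_1=x_2+x_0}&=x_0^KY(Y(a,x_0)b,x_2).\label{ass}
\end{align}
Let $Y^\zeta(a,x)$ be obtained from $Y(a,x)$ by the substitution $x^{1/T}\mapsto\zeta x^{1/T}$. We call $W$ {\em $g$-twisted} if $Y^\zeta(a,x)=Y(ga,x)$ for all $a$. A {\em weak module} is a $1$-twisted module.
\end{definition}

Let $g^T=1$ and $V^r=\{a\mid ga=\zeta^{-r}a\}$. For $g$-twisted modules, (\ref{loc}) and (\ref{ass}) are equivalent to the twisted Jacobi identity \cite{Li1}; with divided derivatives, the usual proof needs only $p\nmid T$. We use the following form of it. For $a\in V^r$ and $f\in x^{r/T}k((x))$ put $a[f]=\Res_xf(x)Y(a,x)$. Then for $l\in\Z$,
\begin{equation}\label{jac}
\begin{split}
\sum_{j\ge0}(a_{l+j}b)[f_2\,\partial^{(j)}f_1]=\Res_{x_1}\Res_{x_2}f_1(x_1)f_2(x_2)&\bigl((x_1-x_2)^lY(a,x_1)Y(b,x_2)\\
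&-(-x_2+x_1)^lY(b,x_2)Y(a,x_1)\bigr).
\end{split}
\end{equation}

A module is {\em admissible} if it has a $\frac1T\Z$-grading $\bigoplus W(n)$, bounded below, in which $a_m$ has degree $\wt a-m-1$. We call $V$ {\em rational} if every admissible untwisted module is a direct sum of irreducible admissible modules. It does not matter whether these notions are understood in the graded sense. Indeed, a retraction onto a graded submodule may be replaced by its part of degree zero. Also, if an admissible module has no proper nonzero graded submodule, then any nonzero vector can be moved into the lowest degree by acting on its top component. So the module is irreducible.

If $M$ is admissible with finite dimensional homogeneous subspaces, we let $M'=\bigoplus M(n)^*$ with the transposed operators,
$$\langle Y(a,x)w',w\rangle=\langle w',Y(a,x)w\rangle.$$
These take values in $M'((x^{-1/T}))$ and satisfy (\ref{loc}) and (\ref{ass}). We regard $M'$ as a module at $\infty$.

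For $\ba\in V_{m_1}\otimes\cdots\otimes V_{m_n}$ we write $Y(\ba,x)$ for the product of vertex operators in the variables $x_1,\dots,x_n$, and put
$$\Pi(x)=\Pi_\ba(x)=\prod_{i<j}(x_i-x_j)^{2(m_i+m_j)},\qquad \Pi(y)Y(\ba,y)\1=\sum_{d\in\Z_{\ge0}^n}\ba_d\,y^d.$$
For $w$ in a module $W$ of index $T$, the series $\Pi(x)Y(\ba,x)w$ lies in $W((x_1^{1/T},\dots,x_n^{1/T}))$ and does not depend on the order of the operators. Iterating (\ref{ass}) gives
\begin{equation}\label{taylor}
\bigl(\Pi(x)Y(\ba,x)w\bigr)\big|_{x_i=x+y_i}=\sum_dy^d\,Y(\ba_d,x)w.
\end{equation}
This Taylor expansion along the diagonal is injective, since the homogeneous components of the series are Laurent polynomials in the $x_i^{1/T}$. We shall also cancel factors $x_i-x_j$ freely in iterated Laurent series.

\begin{lem}\label{basic}
Let $W$ be a module of index $T$ and $w\in W$.

(1) The vectors $a_mw$ span a submodule.

(2) If $V$ is simple and $w,a^1,\dots,a^n$ are nonzero, then $Y(a^1,x_1)\cdots Y(a^n,x_n)w\ne0$.
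\end{lem}

\pf A functional that kills all $a_mw$ kills all $Y(a,x_1)Y(b,x_2)w$, by (\ref{taylor}). This gives (1). By (\ref{ass}), the set of $a$ with $Y(a,x)w=0$ is a submodule of $V$, which does not contain $\1$ if $w\neq 0$. This gives (2) by induction. \qed

\medskip
The next lemma is a weak form of the spanning set theorem of \cite{Bu}.

\begin{lem}\label{span}
Let $V$ be $C_2$-cofinite and $g^T=1$. Let $S$ be a finite set of homogeneous $g$-eigenvectors of positive weight that spans $V$ modulo $k\1+C_2(V)$. Let $W$ be a finitely generated $g$-twisted module. For every $n$ there is a finite dimensional subspace $F$ such that $W$ is spanned by the vectors
$$a^1_{m_1}\cdots a^l_{m_l}w,\qquad a^i\in S,\quad m_i\le-n,\quad w\in F.$$
The same holds, with $m_i\ge n$, for a finitely generated submodule of a dual $M'$.
\end{lem}

\pf Let $\mathcal F_j$ be the span of the vectors obtained from the generators by modes of homogeneous vectors whose weights have sum at most $j$. By (\ref{jac}) with $l=0$, the induced operators $\bar a_m$ on the associated graded space commute. By (\ref{ass}), all modes of $a_lb$ map $\mathcal F_j$ into $\mathcal F_{j+\wt a+\wt b}$, and
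$$\bar Y(a_{-1}b,x)=\bar Y(a,x)\bar Y(b,x),\qquad \bar Y(C_2(V),x)=0.$$
So the graded space is finitely generated over the commutative algebra $B$ generated by the $\bar a_m$ with $a\in S$. We have $\bar a_m=0$ for large $m$, since it kills the generators. Thus $\bar Y(a,x)\in B((x^{1/T}))$. This series is nilpotent, because $(a_{-1})^j\1\in C_2(V)$ for large $j$. Reducing modulo prime ideals, we see that all its coefficients are nilpotent. Hence the $\bar a_m$ with $m>-n$ generate a finite dimensional algebra, and the lemma follows by induction on $j$. The proof at $\infty$ is the same. \qed

\begin{corollary}\label{fg}
Let $V$ be $C_2$-cofinite. Every cyclic $g$-twisted module is a quotient of a cyclic admissible one, and finitely generated admissible $g$-twisted modules have finite dimensional homogeneous subspaces. If $V$ is also rational, then every weak module is a direct sum of irreducible admissible modules.
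\end{corollary}

\pf Let $w$ generate $W$. Let $a_m$ act on $W\otimes k[q^{\pm1/T}]$ as $a_m\otimes q^{\wt a-m-1}$. The submodule generated by $w\otimes1$ is graded and maps onto $W$. By Lemma \ref{span} with $n$ large, any finitely generated graded module is bounded below and has finite dimensional homogeneous subspaces. \qed

\section{The vertex algebra $V_L$ over $k$}

Let $L\ne0$ be a positive definite even lattice with basis $\alpha_1,\dots,\alpha_d$, dual lattice $L^\circ$ and the usual bimultiplicative cocycle $\epsilon$. Over $\mathbb Q$ we have
$$Y(e^\alpha,x)=E^-(\alpha,x)E^+(\alpha,x)e_\alpha x^\alpha,\qquad E^{\pm}(\alpha,x)=\exp\Bigl(\mp\sum_{n>0}\frac{\alpha(\pm n)}{n}x^{\mp n}\Bigr).$$
Let $P$ and $P^*$ be the graded polynomial rings over $\Z$ in the nonconstant coefficients of the $E^-(\alpha_i,x)$ and of the $E^+(\alpha_i,x)$, respectively. The series $E^+(\alpha,x)$ acts on $P$ as the ring homomorphism
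$$E^-(\beta,y)\mapsto(1-y/x)^{(\alpha,\beta)}E^-(\beta,y).$$
The group $P\otimes\Z[L]$ is the integral form of $V_L$ generated by the $e^\alpha$. It is stable under the $L(1)^n/n!$ and under the involution $\theta$ lifting $-1$, and the invariant form is integral on it \cite{B}, \cite{DG}, \cite{Mc1}. For $\lambda\in L^\circ$ the group $P\otimes\Z[L+\lambda]$ is a module for it. From now on $V_L$, $V_{L+\lambda}$, $P$ and $P^*$ denote the tensor products with the ground field, and $V_L^+=V_L^{\langle\theta\rangle}$. Note that $\theta$ has order two also when $p=2$.

These algebras were studied for $p>0$ in \cite{Mu}. We give a proof of what we need that covers all $p$.

\begin{proposition}\label{VL}
If $p\nmid\det L$, then $V_L$ is self-dual, rational and $C_2$-cofinite.
\end{proposition}

\pf The action gives pairings $P^*_n\times P_n\to k$. Over $\Z[1/\det L]$ we may replace the $\alpha_i$ in the definition of $P^*$ by the negatives of the dual basis. The pairing then becomes the $d$-th tensor power of the Hall inner product on symmetric functions, so it is perfect. Up to signs it is the invariant form on $Pe^{-\alpha}\times Pe^{\alpha}$. Hence $V_L$ is self-dual.

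Let $W$ be a weak module and $w\in W$. Put
$$\Phi=\prod_{i<j}\epsilon(\beta_i,\beta_j)(x_i-x_j)^{-(\beta_i,\beta_j)}\,Y(e^{\beta_1},x_1)\cdots Y(e^{\beta_n},x_n).$$
Multiply $\Phi w$ by a high power of $\prod(x_i-x_j)$ and apply (\ref{taylor}). The Taylor expansion is divisible by the same power of $\prod(y_i-y_j)$. Therefore $\Phi w\in W((x_1,\dots,x_n))$, and its Taylor expansion is $Y(\prod_iE^-(\beta_i,y_i)e^{\sum\beta_i},x)w$. It follows that $\Phi w$ is symmetric in the pairs $(\beta_i,x_i)$, and that setting $x_1=x_2$ replaces $\beta_1,\beta_2$ by $\beta_1+\beta_2$. By symmetry, its pole order in $x_i$ is at most that of $Y(e^{\beta_i},x)w$.

Let $\mathcal S$ be the polynomial algebra in the coefficients of series $X^\beta(x)=\sum_{m\in\Z}X^\beta_mx^m$, $\beta\in L$. Define a linear map $q_w:\mathcal S\to W$ by $q_w(\prod X^{\beta_i}(x_i))=\Phi w$. By the above, $q_w$ factors through a quotient ring $B$ for which $\beta\mapsto X^\beta(x)$ is a homomorphism $L\to B((x))^\times$. Recall that after decomposing $B$ into a finite product, a unit of $B((x))$ is uniquely the product of a power of $x$, a unit of $B[[x]]$, and an element of $1+x^{-1}B[x^{-1}]$ with nilpotent nonconstant coefficients \cite{CC}. Hence, for some finite $\Sigma\subset L^\circ$ and some $n$, the map $\mathcal S\to B$ factors through
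$$\rho:\mathcal S\to\prod_{\lambda\in\Sigma}k[L]\otimes P\otimes P^*/P^*_{>n},\qquad X^\beta(x)\mapsto\bigl(x^{(\beta,\lambda)}e^\beta\otimes E^-(\beta,x)\otimes E^+(\beta,x)\bigr)_\lambda.$$
Any such $\rho$ is onto, by existence and uniqueness of the factorization over the image of $\rho$.

For $v\in P_{\le n}e^\lambda\subset V_{L+\lambda}$, the vector $q_v(f)$ is obtained by applying the $\lambda$-component of $\rho(f)$ to $v$, with $P^*$ acting first. Since the pairings are perfect, this has two consequences.

First, $V_{L+\lambda}$ is irreducible. Indeed, as $\rho$ is onto for every $\Sigma$ and $n$, we can isolate one charge in a nonzero vector, lower it to some $e^\mu$, and then reach every vector.

Second, $\rho(f)=0$ if $q_v(f)=0$ for all $\lambda\in\Sigma$ and all $v\in P_{\le n}e^\lambda$. To see this, test the terms of $\rho(f)$ of lowest degree in $P^*$ on vectors of that degree. Choose bases of these spaces $P_{\le n}e^\lambda$ and assemble them into one vector $v^*$ in a finite direct sum of modules $V_{L+\lambda}$. Then $\ker q_{v^*}\subset\ker q_w$. Any product of modes of the $e^\beta$ sends $v^*$ and $w$ to $q_{v^*}(f)$ and $q_w(f)$ with the same $f$. So $v^*\mapsto w$ extends to a homomorphism on the submodule generated by $v^*$. Thus every weak module is a direct sum of modules $V_{L+\lambda}$.

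For $C_2$-cofiniteness we argue as in \cite{Li2}. Identify the full dual of $V_L$ with $\prod_n(V_L)_n$ by the form. The vectors $\xi$ such that $a_m\xi=0$ for each $a$ and all large $m$ form a weak module. By (\ref{form}) it contains $(V_L/C_2(V_L))^*$. A lowest vector of an irreducible summand is killed by all modes of negative degree, and so are its homogeneous components. As $V_L$ is simple, it is a multiple of $\1$. The weak module is therefore $V_L$ itself, and so $V_L/C_2(V_L)$ has only finitely many nonzero graded pieces. \qed

\section{Semisimplicity of twisted modules}

In this section $V$ is self-dual, rational and $C_2$-cofinite, and $g^T=1$ with $p\nmid T$. We prove that $g$-twisted modules are completely reducible.

We first define coinvariants. Let $R$ be a commutative $k$-algebra. A {\em module over $R$} is a module with an $R$-action commuting with all modes. Let $x_1,\dots,x_l\in R$ have invertible differences, and let $e_i\in\{0,\pm1\}$ have sum $1$. Attach to $x_i$ a $g^{e_i}$-twisted module $W_i$ over $R$, with operators $Y(a,z-x_i)$. Attach to $\infty$ the module $D\otimes R$, where $D$ is a graded submodule of the dual of a finitely generated admissible $g$-twisted module. At each of these points fix an expansion of $y=\prod(z-x_i)^{e_i/T}$.

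For $a\in V^r$ and $f\in y^rR[z,\prod(z-x_i)^{-1}]$, the product of $f$ with the vertex operator of $a$ at any of the points has only integral powers. The sum $a[f]$ of the residues acts on the tensor product over $R$ of all the modules. The quotient by the images of all $a[f]$ is denoted by $\langle D,W_1,\dots,W_l\rangle$. It commutes with extension of scalars and with directed unions in $D$.

We need a factorization theorem of the kind proved in \cite{NT}, \cite{DGT}, in which only the intermediate modules are known to be semisimple. Let
$$R=k[[t]],\quad \K=k((t)),\quad \{x,x'\}=\{0,1\},\quad u=x\pm t^T,\quad y^T=\frac{z(z-1)}{z-u}.$$
Attach to $x$ and $u$ finitely generated $g$- and $g^{-1}$-twisted modules $W_x$ and $W_u$ over $\K$. Attach to $x'$ a finitely generated $g$-twisted module $W_{x'}$ over $R$. Write $y=y_0\eta$, where
$$y_0^T=z-x',\qquad \eta^T=(z-x)/(z-u).$$
At $x$ and $u$ we take for $y_0$ one fixed root in $k[[z-x]]$, and this defines $\eta$. At $x'$ and $\infty$ we take $\eta\equiv1$ modulo $t$, and this defines $y_0$.

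Put $h=(z-x)(z-u)$ and $\cO=R[z,h^{-1}]$. For $a\in V^r$ and $f\in\eta^r\cO$, let $a[f]$ act on $W_x\otimes_\K W_u$ by the sum of the two residues. Let $\Lambda$ be the $R$-submodule generated under these operators by the tensor products of finite generating sets of $W_x$ and $W_u$. Each vector is killed by $a[\eta^rh^jR[z]]$ for large $j$, and $R[z]/(h^j)=R[[z-x]]/(h^j)$. So the action on $\Lambda$ extends to $f\in\eta^rR[[z-x]][h^{-1}]$. By the Chinese remainder theorem, $\K\Lambda=W_x\otimes_\K W_u$.

\begin{lem}\label{nearby}
Each $\Lambda/t^n\Lambda$ is a finitely generated weak $V$-module at $x$. There are free $R$-modules $H_X$ of finite rank, indexed by the irreducible $V$-modules $X$ and almost all zero, with compatible isomorphisms
$$\Lambda/t^n\Lambda\cong\bigoplus_XX\otimes H_X/t^nH_X.$$
Endomorphisms of $W_x$ act naturally on $\K\otimes_RH_X$.
\end{lem}

\pf The operators $a[f]$ satisfy (\ref{jac}), where for $l<0$ we use the expansion
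$$\frac1{z_1-z_2}=\frac{h(z_1)-h(z_2)}{z_1-z_2}\sum_{j\ge0}\frac{h(z_2)^j}{h(z_1)^{j+1}}$$
in the first term and the opposite expansion in the second. Indeed, when both residues are taken at the same point, these are the usual expansions, and we get (\ref{jac}) for $W_x$ or for $W_u$. When they are taken at different points, $z_1-z_2$ is an invertible power series and the operators commute. So those terms cancel.

Modulo $t^n$ the element $u-x$ is nilpotent. Thus $\eta^r\cO$ becomes $(R/t^n)[z,(z-x)^{-1}]$ and the expansions become the usual ones. The operator $\1[f]$ becomes the residue at $x$. So $\Lambda/t^n\Lambda$ is a weak module, and it is finitely generated.

By Corollary \ref{fg} it is semisimple. An endomorphism of an irreducible $X$ preserves its finite dimensional lowest degree subspace, so it is a scalar. As $\Lambda$ is torsion free and $\Hom_V(X,-)$ is exact, $\Hom_V(X,\Lambda/t^n\Lambda)$ is free over $R/t^n$. Its rank is the multiplicity of $X$ in $\Lambda/t\Lambda$. We take for $H_X$ the inverse limit. Finally, an endomorphism of $W_x$ maps $\Lambda$ into some $t^{-j}\Lambda$. \qed

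\begin{proposition}\label{fact}
There is an isomorphism
$$\langle D,W_{x'}\otimes_R\K,W_u,W_x\rangle\cong\bigoplus_X\langle D,W_{x'},X\otimes R\rangle\otimes_R\K\otimes_RH_X.$$
It is natural in $D$ and commutes with endomorphisms of $W_x$ and $W_{x'}$. On the right, $X$ is attached to $x$ and $y$ is replaced by $y_0$.
\end{proposition}

\pf By taking unions we may assume that $D$ is finitely generated. Let $Q$ be the quotient of $D\otimes W_{x'}\otimes_R\Lambda$ by the $a[f]$ with $f\in y^r\cO[(z-x')^{-1}]$. The left side is $Q\otimes_R\K$.

We claim that $Q$ is finitely generated over $R$. Since $h$ and $z-x'$ are coprime in $R[z]$, finitely many vectors $w_i$ generate $W_{x'}\otimes_R\Lambda$ under the parts of the $a[f]$ at the finite points. So $Q$ is spanned by the $D\otimes w_i$. For $a\in S\cap V^r$ take $f=y^rh^j(z-x')^jz^l$, with $j$ large and $l\ge0$. Then $a[f]$ kills the $w_i$. On $D\otimes R$ it acts as a unit times $a_m$ plus a combination of the $a_{m'}$ with $m'<m$, which raise the degree less. All large $m\in r/T+\Z$ occur in this way. The claim follows from Lemma \ref{span} by induction on the degree in $D$. In the same way $\langle D,W_{x'},X\otimes R\rangle$ is finitely generated.

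Modulo $t^n$, $\eta$ is a unit of $(R/t^n)[z,(z-x)^{-1}]$, so the functions $f$ for $y$ become those for $y_0$. Lemma \ref{nearby} now gives natural isomorphisms
$$Q/t^nQ\cong\bigoplus_X\langle D,W_{x'},X\otimes R\rangle\otimes_RH_X/t^nH_X.$$
Finitely generated $R$-modules are complete. We pass to the limit and invert $t$. \qed

\medskip
Next we use self-duality to create a pair of twisted modules from the vacuum. Let $M$ be an irreducible admissible $g$-twisted module. Then $M'$ is irreducible too. Let $u$ be an indeterminate, and put
$$\F=k(u^{1/T},(1-u)^{1/T}),\qquad \tau=u-1,\qquad \gamma(z)=\frac{z-1}{z-u}=1+\frac{\tau}{z-u}.$$
Consider the operators
\begin{equation}\label{pull}
Y\bigl(\tau^{L(0)}a^\dagger(z-u),\gamma(z)\bigr).
\end{equation}
Expand them at $z=1$ on $M\otimes\F$ and at $z=u$ on $M'\otimes\F$, choosing an expansion of $\gamma^{1/T}$ at each point. By (\ref{inv}) we obtain a $g$-twisted module $M^+$ at $1$ and a $g^{-1}$-twisted module $M^-$ at $u$. The map $a\mapsto a^\dagger$ is triangular and invertible, so both modules are cyclic.

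We put $y=z^{1/T}\gamma^{1/T}$. Here $z^{1/T}$ has leading coefficient $1$ at $0,1,\infty$ and $u^{1/T}$ at $u$, and $\gamma^{1/T}$ has the values $u^{-1/T}$ at $0$ and $1$ at $\infty$. There are two embeddings $\F\subset k((t))$:
\begin{align*}
\text{(I)}&\quad u^{1/T}=t,\quad(1-u)^{1/T}=(1-t^T)^{1/T};\\
\text{(II)}&\quad(1-u)^{1/T}=t,\quad u^{1/T}=(1-t^T)^{1/T}.
\end{align*}
Under (I), $M^+$ and the expansion of $y$ at $1$ are defined over $R$. Under (II) we have $y_0=z^{1/T}$ and $\eta=\gamma^{1/T}$.

\begin{lem}\label{pair}
Under {\rm(II)}, take $x=1$, $W_x=M^+\otimes_\F\K$ and $W_u=M^-\otimes_\F\K$. Then $H_V\ne0$.
\end{lem}

\pf Define a $\K$-linear map $\mathcal Y:W_x\otimes_\K W_u\to V((t))$ by
$$(v,\mathcal Y(m\otimes m'))=\langle m',Y(\tau^{L(0)}v,1)m\rangle\qquad(v\in V,\ m\in M,\ m'\in M').$$
It is nonzero, as we see by taking $v=\1$. For $a\in V^r$, the series
$$\langle m',Y(a,w)Y(\tau^{L(0)}v,1)m\rangle$$
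represents a function in $w^{-r/T}\K[w^{\pm1},(w-1)^{-1}]$. Its expansions at $0$, $\infty$ and $1$ give the action of $a$ on $m$, $m'$ and $\tau^{L(0)}v$. Replace $a$ and $w$ as in (\ref{pull}). We obtain an element of $\eta^{-r}\K[z,h^{-1}]$ whose expansions at $1$ and $u$ give the actions on $M^+$ and $M^-$. Its expansion at $\infty$ is
$$\bigl(Y(a^\dagger(z-u),(z-u)^{-1})v,\mathcal Y(m\otimes m')\bigr)=\bigl(v,Y(a,z-u)\mathcal Y(m\otimes m')\bigr).$$
By the residue theorem, $\mathcal Y\circ a[f]=\bigl(\Res f\,Y(a,z-u)\bigr)\circ\mathcal Y$ for $f\in\eta^r\cO$, where on the right $f$ is expanded in $k[(z-u)^{\pm1}][[t]]$. These operators preserve $V[[t]]$. So there is a largest $j$ with $\mathcal Y(\Lambda)\subset t^jV[[t]]$. Reducing $t^{-j}\mathcal Y$ modulo $t$ gives a nonzero homomorphism $\Lambda/t\Lambda\to V$. \qed

\begin{lem}\label{regular}
Let $A$ be a $k$-algebra and $\Omega\supset k$ a field. Let $\mathcal A$ be a left and $\mathcal B$ a right $A\otimes\Omega$-module. If the $A$-bimodule $A$ is a direct summand of $\mathcal A\otimes_\Omega\mathcal B$, then $\alpha\in\alpha A\alpha$ for every $\alpha\in A$.
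\end{lem}

\pf Let $\pi$ be the projection onto $A$. Write the image of $1$ as $\xi=\sum_{i=1}^np_i\otimes q_i$, with both families linearly independent. Since $\alpha\xi=\xi\alpha$, the spans of the $p_i$ and of the $q_i$ are stable under $\alpha$. Identify their tensor product with the $n\times n$ matrices, so that $\xi$ is the identity. Then $\alpha$ acts on both sides as multiplication by the same matrix $\rho$. Choose a matrix $\sigma$ with $\rho\sigma\rho=\rho$. Then $\alpha\pi(\sigma)\alpha=\pi(\alpha\xi)=\alpha$. \qed

\begin{theorem}\label{twisted}
Every $g$-twisted $V$-module is a direct sum of irreducible admissible modules.
\end{theorem}

\pf If there is a nonzero $g$-twisted module, Corollary \ref{fg} provides an irreducible admissible one, and we form $M^\pm$ from it. Let $N$ be a finitely generated admissible $g$-twisted module, attached to $0$. Let $A$ be its algebra of endomorphisms of degree zero. Choose a field $\Omega$ containing both completions (I) and (II) over $\F$. Consider the $A$-bimodule
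$$\mathcal H=\Hom_\F\bigl(\langle N',M^+,M^-,N\otimes\F\rangle,\Omega\bigr).$$

Apply Proposition \ref{fact} under (I), with $x=0$. The two actions of $A$ are then on different tensor factors, and the $H_X$ have finite rank. So $\mathcal H$ is a finite direct sum of bimodules $\mathcal A_X\otimes_\Omega\mathcal B_X$. It is thus a direct summand of a single bimodule $\mathcal A\otimes_\Omega\mathcal B$.

Now apply it under (II), with $x=1$. By Lemma \ref{pair}, $\mathcal H$ has the direct summand
$$\mathcal H_1=\Hom_k(\langle N',V,N\rangle,\Omega),$$
where $V$ is attached to $1$. There is a bimodule map $A\to\mathcal H_1$, sending $\alpha$ to the functional $w'\otimes v\otimes w\mapsto\langle w',Y(v,1)\alpha w\rangle$. It has a left inverse: set $v=\1$, restrict to $w'$ and $w$ of equal degree, and apply a $k$-linear retraction $\Omega\to k$. The resulting operator on $N$ commutes with all modes, since functions regular at $1$ act as zero on $\1$. So Lemma \ref{regular} applies to $A$.

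Take $N=N_1\oplus N_2$, where $N_1\subset N_2$ are finitely generated admissible modules. Let $\alpha$ be the inclusion of $N_1$ in $N_2$, extended by zero. From $\alpha\in\alpha A\alpha$ we see that $N_1$ is a direct summand of $N_2$.

A finitely generated admissible module is a finite direct sum of graded indecomposable ones, because it is generated by a finite dimensional sum of homogeneous subspaces. By what we have proved, each of these is generated by any nonzero homogeneous vector, so it is irreducible. Corollary \ref{fg} completes the proof. \qed

\section{From $V^G$-modules to twisted modules}

In this section $V$ is any simple vertex algebra of CFT type, $G\ne1$ is a finite automorphism group, and $U=V^G$. For each $g\ne1$ choose a homogeneous $d_g$ with $gd_g\ne d_g$, and put
$$\delta=\bigotimes_{g\ne1}(d_g-gd_g).$$
For a set $I$ of positions, let $\Inv_I\subset V^{\otimes n}$ consist of the tensors fixed by $G$ acting diagonally in the positions of $I$.

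The two identities below come from commutative algebra. The first is the dual basis formula of Galois theory \cite{CHR}. The second is used in the proof of Noether's bound in positive characteristic \cite{F}.

\begin{lem}\label{ident}
(1) Let $\ba$ be a tensor occupying the set of positions $I$. Then
\begin{equation}\label{dual}
\delta\otimes\ba=\sum_{h\in G}\ \bigotimes_{g\ne1}(hd_g-gd_g)\otimes h\ba .
\end{equation}
In particular $\delta\otimes\ba\in\sum_J\Inv_{I\cup J}$, where $J$ runs over the sets of positions of $\delta$.

(2) Let $p\nmid|G|$, and let $J_b$, $b\in G$, be disjoint sets of positions. Then $V^{\otimes n}=\sum_B\Inv_{J_B}$, where $B$ runs over the nonempty subsets of $G$ and $J_B=\bigcup_{b\in B}J_b$.
\end{lem}

\pf In (\ref{dual}) the terms with $h\ne1$ vanish. Expanding the product gives the second assertion. For (2), let $h_J$ denote the action of $h$ in the positions of $J$. Then $\sum_h\prod_b(1-(hb)_{J_b})=0$, since each product has a zero factor. Expanding expresses $|G|$ times the identity as a sum of operators with images in the $\Inv_{J_B}$. \qed

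\begin{lem}\label{sectors}
Let $W$ be a module of index $T$ on which the vertex operators of $U$ have only integral powers. Then $W$ is a sum of $g$-twisted submodules with $g\in G$ and $g^T=1$.
\end{lem}

\pf Put $D_g(a,x)=Y^\zeta(a,x)-Y(ga,x)$, and let $W_g$ be the common kernel of all $D_g(a,x)$. All the operators $Y$ and $Y^\zeta$ are mutually local. So $W_g$ is a $g$-twisted submodule, and $g^T=1$ if $W_g\ne0$, by Lemma \ref{basic}. In the following computation we suppress the variables and multiply by a high power of their differences, so that all operators commute.

If $\ba$ is $G$-invariant, then all $\ba_d$ lie in $U$, and (\ref{taylor}) gives $Y^\zeta(\ba)=Y(\ba)$. Apply this to the invariant tensors in the expansion of (\ref{dual}). For every $\ba$ we obtain
$$Y^\zeta(\delta)Y^\zeta(\ba)=\sum_h\varepsilon_hY(h\ba),\qquad\varepsilon_h=\prod_{g\ne1}\bigl(Y(hd_g)-Y^\zeta(gd_g)\bigr).$$
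Therefore, for arbitrary $c_g\in V$,
$$Y^\zeta(\delta)\prod_{g\in G}D_g(c_g)=\sum_h\varepsilon_h\prod_{g\in G}Y(hc_g-gc_g)=0.$$
By Lemma \ref{basic}(2), $\prod_gD_g(c_g)=0$.

It follows that for each $g$ the products $\prod_{h\ne g}D_h(c_h)$ vanish on $\bar W=W/\sum W_g$. Suppose that $\bar W\ne0$. Apply modes of the $D_h$ with distinct $h$ to a nonzero vector for as long as the result is nonzero. We find a nonzero vector of $\bar W$ killed by all $D_g(a)$ for some $g$. On it, $\prod_{h\ne g}D_h(c_h)$ acts as $\prod_{h\ne g}Y(gc_h-hc_h)$. This is nonzero for suitable $c_h$ by Lemma \ref{basic}(2), a contradiction. \qed

\medskip
For the rest of the section let $p\nmid|G|$, and let $T$ be the largest divisor of $|G|!$ that is nonzero in $k$. We construct a module of index $T$ from linear maps on $V$, following Li's regular representations \cite{Li3}. Put $z_i=1+x_i$ and
$$\cO_n=k[z_1^{\pm1/T},\dots,z_n^{\pm1/T}]\subset k[[x_1,\dots,x_n]].$$
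Let $Z$ be a vector space and $\phi\in\Hom(V,Z)$. For $\ba\in V_{m_1}\otimes\cdots\otimes V_{m_n}$ and homogeneous $v$ put
$$F_\phi(\ba,v)=\Pi_{\ba\otimes v}(x_1,\dots,x_n,0)\,\phi(Y(\ba,x)v)\in Z[[x_1,\dots,x_n]].$$
Let $\cD$ be the space of those $\phi$ that satisfy the following conditions.

(a) All $F_\phi(\ba,v)$ lie in $Z\otimes\cO_n$.

(b) For each homogeneous $a\in V$, the exponents of $z_1$ in $F_\phi(a,v)$ are bounded below independently of $v$. They are integers if $a\in U$.

For $\phi\in\cD$, the series $\phi(Y(a,z-1)v)$ represents an element of $Z\otimes k[z^{\pm1/T},(z-1)^{-1}]$. We define $(Y(a,z)\phi)(v)$ to be its expansion at $z=0$.

\begin{lem}\label{D}
$\cD$ is a module of index $T$, on which $U$ has only integral powers.
\end{lem}

\pf By (b), $Y(a,z)\phi$ is a Laurent series in $z^{1/T}$. Expanding in the other variables at $1$, we see that the conditions on exponents in (b) also hold for the variable of $a$ in any $F_\phi(a\otimes\ba,v)$. Let $z_0$ be this variable. The series $F_{a_m\phi}(\ba,v)$ is obtained as follows: divide $F_\phi(a\otimes\ba,v)$ by the powers of $z_0-1$ and $z_0-z_i$ occurring in $\Pi$, expand at $z_0=0$, and take the coefficient of $z_0^{-m-1}$. This introduces only integral powers of the $z_i$, bounded below independently of $v$. So $a_m\phi\in\cD$.

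For $K=2(\wt a+\wt b)$ it follows that $(z_1-z_2)^K(Y(a,z_1)Y(b,z_2)\phi)(v)$ is the expansion at $0$ of the function represented by $(x_1-x_2)^K\phi(Y(a,x_1)Y(b,x_2)v)$. This gives (\ref{loc}). The coefficients of $x_0^j$ on the two sides of (\ref{ass}), evaluated at $\phi$ and $v$, are expansions of elements of $Z\otimes k[z_2^{\pm1/T},(z_2-1)^{-1}]$. These elements agree at $z_2=1$, by associativity in $V$. \qed

\medskip
Now let $N=\bigoplus_{n\ge0}N(n)$ be an admissible $U$-module. Let $\pi$ be the projection onto $Z=N(0)\oplus\cdots\oplus N(m)$. For homogeneous $w\in N$ define
$$\phi(v)=\phi_w(v)=\pi Y(\bar v,1)w,\qquad\bar v=|G|^{-1}\sum_hhv.$$
For homogeneous $u\in U$, the series $\phi(Y(u,z-1)v)$ represents an element of $Z\otimes k[z^{\pm1},(z-1)^{-1}]$. Its expansions at $0$ and $\infty$ are
\begin{equation}\label{ends}
\pi Y(\bar v,1)Y(u,z)w\qquad\text{and}\qquad\pi Y(u,z)Y(\bar v,1)w.
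\end{equation}
So its order at $0$ is at least $-\wt u-\deg w$, and its degree at $\infty$ is at most $m-\wt u$.

Our aim is to show that $\phi\in\cD$. We do this by studying products of many vertex operators, a device also used for $C_2$-cofiniteness in \cite[Appendix A]{H}.

\begin{lem}\label{cluster}
Let $\ba\in\Inv_I$. If $z_i$ is replaced by $sz_i$ for all $i\in I$, then $F_\phi(\ba,v)$ becomes a finite sum $\sum_{j=-C_0}^Cs^jF_j$ with $F_j\in Z[[x]]$. Here $C_0=\deg w+\sum_im_i$, and $C$ depends only on $m$, $\wt v$ and the $m_i$.
\end{lem}

\pf We may assume that $\ba=\ba'\otimes\ba''$, where $\ba'$ is invariant and occupies the positions of $I$. The substitution is $x_i\mapsto(s-1)+sx_i$. By (\ref{taylor}), it turns $\Pi_{\ba'}Y(\ba',x_I)$ into
$$\sum_dx_I^d\,s^{|d|}\,Y(\ba'_d,s-1),\qquad \ba'_d\in U,\quad \wt\ba'_d=\wt\ba'+|d|-\deg\Pi_{\ba'}.$$
The factors of $\Pi$ that link $I$ to the other positions become polynomials in $s$ of bounded degree. So the coefficient of each monomial in $x$ is a finite sum of terms $q(s)s^{|d|}\phi(Y(\ba'_d,s-1)v')$, where $q$ is a polynomial of bounded degree. By (\ref{ends}) it is a rational function with poles only at $0$, $1$ and $\infty$. Its order at $0$ is at least $-C_0$, and its degree at $\infty$ is bounded independently of $d$. It has no pole at $1$, because $F_\phi(\ba,v)$ is a power series. \qed

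\medskip
We can insert copies of $\delta$ into a correlation function and remove them again. By Lemma \ref{basic}, $Y(\delta,y)\1$ has a nonzero coefficient, and some mode of a homogeneous vector $c$ sends this coefficient to $\1$. Put $\beta=c\otimes\delta$. Since $V_0=k\1$ is the lowest weight space,
$$\Pi_\beta(y)Y(\beta,y)\1=P(y)\1+(\text{terms of higher degree})$$
for a nonzero homogeneous polynomial $P$. Put $\tilde\ba=\ba\otimes\beta^{\otimes|G|}$, and index the copies of $\beta$, which we call {\em blocks}, by $b\in G$. Substitute $z_j=s_b+y_j$ for the positions $j$ in the block $b$. By (\ref{taylor}), the terms of lowest order in the $y_j$ give
\begin{equation}\label{extract}
F_\phi(\tilde\ba,v)=\prod_bP(y_{(b)})\cdot Q\cdot F_\phi(\ba,v)+\cdots .
\end{equation}
Here $y_{(b)}$ denotes the variables of the block $b$, and $Q$ is a product of powers of the $s_b-s_{b'}$, $s_b-z_i$ and $s_b-1$. As a polynomial in the $s_b$, its lexicographically leading coefficient is $\pm1$. Thus $F_\phi(\ba,v)$ is recovered from $F_\phi(\tilde\ba,v)$ by operations on the variables of the blocks alone.

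\begin{proposition}\label{alg}
$\phi_w\in\cD$.
\end{proposition}

\pf {\em Supports.} Put $\Gamma=k$ if $p=0$ and $\Gamma=\Z_p$ if $p>0$. For $\lambda\in\Gamma^n$ we have $z^\lambda\in k[[x]]$, and we write $\lambda_I=\sum_{i\in I}\lambda_i$. The operators $\prod z_i^{j_i}\partial_i^{(j_i)}$ span an algebra $\mathcal I$, and they act on $z^\lambda$ by the scalars $\prod\binom{\lambda_i}{j_i}$. In this way $\mathcal I$ is the algebra of polynomial functions on $\Gamma^n$ if $p=0$. If $p>0$ it is the algebra of locally constant functions, by Lucas' theorem. Evaluation at $x=0$ identifies $Z[[x]]$ with $\Hom(\mathcal I,Z)$.

The {\em support} of $F\in Z[[x]]$ is the zero set in $\Gamma^n$ of its annihilator in $\mathcal I$. The support of a finite sum lies in the union of the supports. Suppose that $\lambda_1$ takes only finitely many values on the support of $F$. If $p>0$, then $F$ factors through restriction of functions to the support. So $F$ is a finite sum of terms $z_1^{\lambda_1}F'$, with $F'$ independent of $z_1$. If $p=0$, the Nullstellensatz gives the same conclusion with additional powers of $\log z_1$.

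{\em Proof of (a).} By Lemma \ref{cluster}, the support of $F_\phi$ at a tensor in $\Inv_I$ lies in the set where $\lambda_I$ is an integer between $-C_0$ and $C$. Let $\lambda$ be in the support of $F_\phi(\tilde\ba,v)$. By Lemma \ref{ident}(1), each block $b$ has a subset $J_b$ such that $\lambda_1+\lambda_{J_b}$ is an integer in this range. By Lemma \ref{ident}(2), there is a nonempty $B$ such that $\lambda_{J_B}$ is an integer in this range. Hence
$$|B|\lambda_1=\sum_{b\in B}(\lambda_1+\lambda_{J_b})-\lambda_{J_B}$$
is a bounded integer. So $\lambda_1$ lies in a fixed finite subset of $\frac1T\Z$. By (\ref{extract}), $F_\phi(\ba,v)$ involves only finitely many powers of $z_1^{1/T}$ and of $\log z_1$. The same holds for every variable. This proves (a) if $p>0$.

Let $p=0$. All $F_\phi(\ba,v)$ now lie in $Z\otimes\cO_n[\log z_1,\dots,\log z_n]$. Let $\nu_i$ be the derivative with respect to $\log z_i$, and put $\chi_i=1+\varepsilon\nu_i$ with $\varepsilon^2=0$. By Lemma \ref{cluster}, $\sum_{i\in I}z_i\partial_i$ acts semisimply on $F_\phi$ of a tensor in $\Inv_I$. So $\prod_{i\in I}\chi_i$ fixes this series.

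Let $a$ be the first factor of a pure tensor $\ba$. Let $j$ run over the positions of $\delta$ in two of the blocks, and let $g_j$ be the corresponding group elements. Consider
$$\sum_h(\chi_1ha-a)\otimes\bigotimes_j(\chi_jhd_{g_j}-g_jd_{g_j}),$$
with the remaining factors of $\tilde\ba$ unchanged. This is a sum of terms $\prod_{i\in I}\chi_i$ times a tensor in $\Inv_I$. So the result of applying $F_\phi$ and then the $\chi_i$ is independent of $\varepsilon$. The terms with $h\ne1$ have two factors divisible by $\varepsilon$ and vanish. The term with $h=1$ gives $\varepsilon\nu_1F_\phi(\tilde\ba,v)$. Thus $\nu_1F_\phi(\tilde\ba,v)=0$, and by (\ref{extract}) there are no logarithms.

{\em Proof of (b).} For $a\in U$ the exponents are integers by (\ref{ends}). Let $a\in V$ be homogeneous and $\tilde\ba=a\otimes\beta^{\otimes|G|}$. Divide $F_\phi(\tilde\ba,v)$ by the powers of the $z_j-1$ in $\Pi$, and expand at $z=0$. Call the result $\tilde F$. The same division in (\ref{extract}) replaces $Q$ by a polynomial independent of $v$.

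Let $\lambda_1$ be an exponent in the expansion of $\phi(Y(a,z_1-1)v)$ at $0$. Take the leading monomial of this polynomial in the $s_b$. We find a monomial $z^\lambda$ in $\tilde F$ with the given $\lambda_1$ whose degree in each block is at most a constant $C_1$ independent of $v$.

For a tensor in $\Inv_I$, all monomials of the corresponding expansion satisfy $\lambda_I\ge-C_0$, by Lemma \ref{cluster}. So by Lemma \ref{ident}(1), each block has a subset $J_b$ with $\lambda_1+\lambda_{J_b}\ge-C_0$. Its complement $J'_b$ in the block satisfies $\lambda_{J'_b}\le C_1+C_0+\lambda_1$. Lemma \ref{ident}(2), applied to the $J'_b$, gives a nonempty $B$ with
$$-C_0\le\lambda_{J'_B}\le|B|(C_1+C_0+\lambda_1).$$
Hence $\lambda_1\ge-2C_0-C_1$. \qed

\begin{theorem}\label{embed}
Let $N$ be an admissible $U$-module, and let $N_m$ be its largest submodule contained in $\bigoplus_{n>m}N(n)$. Then $N/N_m$ is a subquotient of the restriction to $U$ of a direct sum of $g$-twisted $V$-modules with $g\in G$.
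\end{theorem}

\pf By Proposition \ref{alg} and (\ref{ends}), $w\mapsto\phi_w$ is a $U$-homomorphism $N\to\cD$. Since $\phi_w(\1)=\pi w$, its kernel lies in $N_m$. Now apply Lemmas \ref{D} and \ref{sectors}. \qed

\section{Rationality of $V^G$}

We keep the notation $U=V^G$, with $V$ simple and $G\ne1$, but make no assumption on $p$ for the moment. A module of index $T$ is {\em equivariant} if $G$ acts on it with $hY(a,x)h^{-1}=Y(ha,x)$.

Given a twisted module $M$, let $\tilde M$ be the space of functions $f:G\to M$, with
$$(a_mf)(h)=(ha)_mf(h),\qquad(h'f)(h)=f(hh').$$
This is an equivariant module and a direct sum of twisted modules, one of which is $M$. As a $U$-module, $\tilde M^G\cong M$. The next lemma is in the spirit of \cite{DM}, \cite{MT}.

\begin{lem}\label{equiv}
Let $W$ be an equivariant module.

(1) If $\sum_hh$ vanishes on $W$, then $W=0$.

(2) Let $p\nmid|G|$, and let $N\subset W^G$ be stable under the modes of $U$. Then the submodule $V\cdot N$ generated by $N$ is $G$-stable, and $(V\cdot N)^G=N$.
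\end{lem}

\pf As in (\ref{dual}), $Y(\delta,x)w=\sum_h\prod_{g\ne1}Y(hd_g-gd_g,x_g)hw$. Multiply by $\Pi$, expand, and move the operators $Y(hd_g,x_g)$ to the right. Each resulting term is a product of operators applied to a series in the image of $\sum_hh$. So (1) follows from Lemma \ref{basic}(2).

For (2), $V\cdot N$ is spanned by the $a_mw$ with $w\in N$, by Lemma \ref{basic}(1). The average of $a_mw$ is $\bar a_mw\in N$. \qed

\begin{proposition}\label{converse}
If $V$ is simple and $V^G$ is rational, then $p\nmid|G|$ and $V$ is rational.
\end{proposition}

\pf The algebra $U$ is generated by $U_0=k\1$ as a module over itself. So it has no proper nonzero graded direct summand, and rationality makes it irreducible. The image of $\sum_hh$ on $V$ is a graded $U$-submodule of $U$, and it is nonzero by Lemma \ref{equiv}(1). It therefore contains $\1$, which gives $p\nmid|G|$.

Let $M_1\subset M$ be admissible $V$-modules. Choose a $U$-complement $N$ of $\tilde M_1^G$ in $\tilde M^G$. By Lemma \ref{equiv}(2), neither $\tilde M_1\cap V\cdot N$ nor $\tilde M/(\tilde M_1+V\cdot N)$ has a nonzero fixed vector. By Lemma \ref{equiv}(1), both vanish. So $\tilde M_1$ is a direct summand of $\tilde M$, and hence $M_1$ is a direct summand of $M$. \qed

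\medskip
We can now prove the main result.

\begin{theorem}\label{main}
Let $V$ be a self-dual $C_2$-cofinite vertex algebra of CFT type over an algebraically closed field of characteristic $p\ge0$, and let $G$ be a finite automorphism group of $V$. Then $V^G$ is rational if and only if $V$ is rational and $p\nmid|G|$.
\end{theorem}

\pf We may assume that $G\ne1$. Necessity is Proposition \ref{converse}. Let $V$ be rational and $p\nmid|G|$.

Every $g$-twisted module $M$ with $g\in G$ is semisimple over $U$. Indeed, $\tilde M$ is semisimple over $V$ by Theorem \ref{twisted}. Let $N$ be a $U$-submodule of $\tilde M^G$. By averaging a projection, we find a $G$-stable complement of $V\cdot N$ in $\tilde M$. Its fixed points are a complement of $N$, by Lemma \ref{equiv}(2).

Let $N$ be an admissible $U$-module generated by a homogeneous vector of degree $m$. By Theorem \ref{embed}, $N/N_{m'}$ is semisimple for every $m'\ge m$. Its graded submodule $N_m/N_{m'}$ is then a graded quotient of $N$. It vanishes in degree $m$, so it is zero. Thus $N_m=\bigcap_{m'}N_{m'}=0$, and $N$ is completely reducible. Every admissible $U$-module is a sum of such modules. \qed

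\begin{corollary}\label{lattice}
Let $L\ne0$ be a positive definite even lattice, $k$ any field of characteristic $p\ge0$, and $G$ a finite automorphism group of $V_L$ over $k$. Then $V_L^G$ is rational if and only if $p\nmid|G|\det L$. In particular, $V_L^+$ is rational if and only if $p\nmid2\det L$.
\end{corollary}

\pf Let $p\nmid|G|\det L$. Over the algebraic closure $\bar k$ we apply Proposition \ref{VL} and Theorem \ref{main}. A retraction onto a submodule over $\bar k$ gives one over $k$, on composing with a $k$-linear retraction $\bar k\to k$. So $V_L^G$ is rational.

For the converse it suffices, as in Proposition \ref{converse}, to find a nonzero graded submodule of $V_L^G$ not containing $\1$. If $p\mid|G|$ and $p\nmid\det L$, the image of $\sum_hh$ is one, by Lemma \ref{equiv}(1).

If $p\mid\det L$, choose $\alpha\in L\setminus pL$ with $(\alpha,L)\subset p\Z$, and put $c=\alpha(-1)\1$. Then $c_n=0$ for $n\ge0$. So $c_{-1}$ commutes with all modes. It is injective, being multiplication by a nonzero element of $P$. The same holds for each $gc$. Hence $\xi=\prod_g(gc)_{-1}\1$ is a nonzero fixed vector. Every $a_m\xi=\prod_g(gc)_{-1}a_m\1$ lies in positive weights, so $\xi$ generates the required submodule. \qed

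\medskip
Combining Corollary \ref{lattice} with Proposition \ref{converse}, we see that for $p\nmid2\det L$ every simple vertex algebra of CFT type having $V_L^+$ as the fixed point algebra of a finite group is rational.

\end{document}
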